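\documentclass[twoside]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Qq}{{\mathcal Q}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\Zz}{{\mathcal Z}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\SFr}{SFr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

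\begin{document}

\title[Star-shaped domains in $S^2\times S^2$]{The topology of the space of symplectic embeddings of a star-shaped domain in $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lalonde and Pinsonnault showed that the space of symplectic embeddings of a round ball in $S^2\times S^2$ has the homotopy type of the frame bundle below a critical capacity $\la$, and a different, constant homotopy type from $\la$ on. We extend this to star-shaped domains without symmetry. The capacity is replaced by two invariants of the characteristic flow on the boundary, the least action $\ell$ and a return time $\tau$. We treat every ratio of areas and every domain for which $\tau$ is less than the area of the smaller factor. This includes a $C^\infty$-neighborhood of each ball that embeds. The embedding space is weakly equivalent to the frame bundle if $\tau<\la$, and to the space of large balls if $\ell\ge\la$. For nondegenerate flows we find all the intermediate critical values, which are actions of unknotted closed characteristics, and we describe the change in homology at each of them. Smallness alone is not enough: for the convex domain $|z_1|^4+|z_2|^4\le1$ the homotopy type can change at arbitrarily small scales. The proofs replace the blow-up by a duality with positive currents on a manifold with a cylindrical end.
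\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{se:intro}

Let $M_\mu=(M,\om)$ be $S^2\times S^2$ with the product form whose factors, in classes $B$ and $F$, have areas $\mu\ge1$ and $1$. Write
$$\mu=k+\la,\qquad k\in\Z,\quad 0<\la\le1 .$$
A {\em domain} will be a compact set $X\subset(\R^4,\om_0)$ containing $0$ in its interior, whose boundary $Y$ is smooth and transverse to the radial vector field. We put $X(s)=\sqrt s\,X$. We denote by $\Emb(X,\mu)$ the space of symplectic embeddings of $X$ in $M_\mu$, with the $C^\infty$-topology. The derivative at $0$ defines a map $j:\Emb(X,\mu)\to\SFr(\mu)$ to the bundle of symplectic frames of $M_\mu$.

The round ball $B^4(c)$ of capacity $c$ embeds exactly when $c<1$. For $\mu\le2$, Lalonde and Pinsonnault \cite[Theorems 1.6 and 1.7]{LP} proved that $j$ is an equivalence for $c<\la$ and that the homotopy type is constant for $\la\le c<1$. In the latter range, the nonzero rational homotopy groups of the space of unparametrized balls have ranks $2,3,1$ in degrees $2,3,4$. Pinsonnault \cite{P} treated all $\mu$, and Anjos, Lalonde and Pinsonnault \cite{ALP} computed the rational homotopy type. Other rational targets and several balls are studied in \cite{ALLP,AKP,AKP2}.

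These works pass through the symplectic blow-up, which uses the fact that the characteristic flow on a round sphere is a circle action. For other domains the available results are of a different kind. They include connectedness for ellipsoids and concave toric domains \cite{McE,CG}, its failure for many convex toric domains \cite{GU,Co}, and essential tori of ellipsoid embeddings \cite{CM}. Our aim is to determine the weak homotopy type for domains whose characteristic flow need not even be integrable.

Let $\al$ be the restriction to $Y$ of the standard Liouville form, $\xi$ its kernel and $R$ its Reeb field. The action of a closed orbit $\Ga$ is $\Aa(\Ga)=\int_\Ga\al$, and $\ell(X)$ is the least action. A {\em defining function} of a simple closed orbit $\ga$ is a smooth map $w:Y\to\C$ with $w^{-1}(0)=\ga$ such that $dw:\xi\to\C$ is an orientation preserving isomorphism along $\ga$. Set
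$$
\tau(\ga)=\inf\{T>0:\ d\arg w(R)\ge2\pi/T\text{ on }Y\setminus\ga\text{ for some such }w\}.
$$
Thus $\tau(\ga)$ measures the return time to the pages of an open book with binding $\ga$. Call $X$ {\em nondegenerate} if all closed orbits, including iterates, are nondegenerate. In that case put
$$\tau(X)=\sup_\ga\tau(\ga)\in(0,\infty].$$
For a degenerate domain, let $\tau(X)$ be the lower limit of $\tau(X')$ as nondegenerate domains $X'$ converge smoothly to $X$. Both $\ell(X(s))$ and $\tau(X(s))$ are linear in $s$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mu\ge1$ and let $X$ be a domain with $\tau(X)<1$. Then $\Emb(X,\mu)$ is nonempty and connected. Moreover,
\begin{enumerate}
\item if $\tau(X)<\la$, the map $j:\Emb(X,\mu)\to\SFr(\mu)$ is a weak homotopy equivalence;
\item if $\ell(X)\ge\la$, the space $\Emb(X,\mu)$ is weakly homotopy equivalent to $\Emb(B^4(c),\mu)$ for every $c\in[\la,1)$.
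\end{enumerate}
\end{theorem}

In case (2), the computations of \cite{LP,P,ALP} therefore apply to $X$. The hypothesis can be checked with the next result.

\begin{prop}\label{prop:examples}
\begin{enumerate}
\item Let $E(a,b)=\{\pi|z_1|^2/b+\pi|z_2|^2/a\le1\}$, with $a\le b$. For each $\eps>0$, one has $\tau<b+\eps$ and $\ell>a-\eps$ on a $C^\infty$-neighborhood of $E(a,b)$.
\item Let $X=\{h(\pi|z_1|^2,\pi|z_2|^2)\le1\}$, where $h$ is homogeneous of degree one and smooth away from $0$, with partial derivatives $h_1,h_2\ge1/T$. Then $\tau(X)\le T$.
\end{enumerate}
\end{prop}

For $X=B^4(c)$, Theorem~\ref{thm:main} thus gives the dichotomy of \cite{LP,P} on the whole range $c<1$. The invariant $\tau$ is also finite for every nondegenerate flow that is right-handed in the sense of Ghys \cite{Gh}; see Section~\ref{se:return}. Florio and Hryniewicz \cite{FH} give a criterion for right-handedness of convex hypersurfaces.

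For a ball the two cases of Theorem~\ref{thm:main} are complementary. In general there is a range between them, in which the single critical value splits into several. Let $\rot(\ga)$ be the rotation number of the linearized flow along a simple orbit $\ga$, in the Seifert framing. We call an iterate $\Ga=\ga^m$ a {\em disc orbit} if $\ga$ is unknotted and either $m=1$ or $m\rot(\ga)\le1$. If $X$ is nondegenerate and $\tau(X)<\infty$, there are finitely many disc orbits. The simple ones are the Hopf orbits, whose relation to embedding problems was found by Edtmair \cite{Ed}. Let $\CZ$ be the Conley--Zehnder index in a global trivialization of $\xi$.

\begin{theorem}[Critical values]\label{thm:walls}
Let $X$ be nondegenerate with $\tau(X)<1$, and let $0<s'<s\le1$. Let $\mathcal D$ be the set of disc orbits $\Ga$ with $s'\Aa(\Ga)<\la\le s\Aa(\Ga)$, and consider the restriction map
$$\Emb(X(s),\mu)\longrightarrow\Emb(X(s'),\mu).$$
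\begin{enumerate}
\item If $\mathcal D$ is empty, this map is a weak homotopy equivalence.
\item If $\mathcal D$ is nonempty and its elements have the same action, it is not. Its relative homology with coefficients in $\Z/2$ is
$$\bigoplus_{\Ga\in\mathcal D}H_{*-d(\Ga)}(\Zz_\Ga;\Z/2),\qquad d(\Ga)=\CZ(\Ga)+4k-3,$$
where $\Zz_\Ga$ is a nonempty space, weakly equivalent to $\Symp(M_\mu)$ when $\Ga$ is simple.
\end{enumerate}
\end{theorem}

For example, if $b/a$ is irrational, the disc orbits of $E(a,b)$ have actions $a,2a,\dots,\lfloor b/a\rfloor a$ and $b$. The first and last of these show that the thresholds in Theorem~\ref{thm:main}(1) and (2) are sharp for such ellipsoids when $b<1$.

One would most like to drop the dynamical hypothesis and prove that $j$ is an equivalence for all sufficiently small copies of any given domain, or at least of any convex one. This is false.

\begin{theorem}\label{thm:counter}
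Let $Q=\{\pi^2|z_1|^4+\pi^2|z_2|^4\le1\}$ and suppose that $\la\le1/2$. There are arbitrarily small $s'<s$ for which $\Emb(Q(s),\mu)\to\Emb(Q(s'),\mu)$ is not a weak homotopy equivalence. In particular, $j$ fails to be one for arbitrarily small copies of $Q$.
\end{theorem}

We do not determine which convex domains have finite $\tau$, nor how the contributions of different critical values in Theorem~\ref{thm:walls} are attached to one another.

The proofs start from McDuff's idea \cite{McA}, also used in \cite{LP}, of comparing the sets of almost complex structures tamed by different forms. We puncture $M$ at the center of the embedding and consider structures with a cylindrical end modeled on $Y$. The embedding space becomes an open set of such structures, which we describe by a version of Sullivan's duality \cite{Su} between taming forms and positive currents (Section~\ref{se:framework}). The main new step is Lemma~\ref{le:intersection}. It bounds the action of a current at the puncture by its intersection number with a punctured fiber, multiplied by the return time. Consequently one section is the only possible obstruction (Section~\ref{se:stability}). Section~\ref{se:walls} studies the strata defined by that section, Section~\ref{se:return} estimates $\tau$, and Section~\ref{se:type} proves Theorems~\ref{thm:main} and~\ref{thm:counter}.

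\section{A general framework for the spaces $\Emb(X,\mu)$}\label{se:framework}

In this section $X$ is any domain. Identify $\R^4\setminus0$ with $\R\times Y$ by $(t,y)\mapsto e^{t/2}y$. Then $\om_0=d(e^t\al)$ and $X(s)\setminus0=\{t\le\log s\}$. Fix a $t$-invariant almost complex structure $I$ that sends $\p_t$ to $R$, preserves $\xi$, and is compatible with $d\al$ on $\xi$. It is tamed by $d(f(t)\al)$ whenever $f$ and $f'$ are positive.

Weak homotopy types are the same whether embeddings, and conditions imposed along their images, are given on $X(s)$ or on an unspecified neighborhood of it. We use whichever is convenient. A compact family of germs is always understood to be defined on a common neighborhood. Thus the homotopy and homology groups of a space of germs are direct limits.

Let $\Pp_s$ be the space of pairs $(\phi,J)$, where $\phi\in\Emb(X(s),\mu)$ and $J$ is an $\om$-tame structure on $M\setminus\phi(0)$ equal to $\phi_*I$ on the image of $\phi$. Forgetting $J$ is a fibration with contractible fibers. Let $\Pp$ be the direct limit of the $\Pp_s$ as $s\to0$, so that $\phi$ becomes a germ at $0$. By Darboux's theorem and the Alexander trick, $j:\Pp\to\SFr(\mu)$ is a weak equivalence (see \cite[\S2.1]{AKP}).

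Let $\Qq_s$ be the space of triples $(\om',\psi,J)$ such that
\begin{itemize}
\item[--] $\om'$ is a symplectic form cohomologous to $\om$, and $\psi:X(s)\to(M,\om')$ is a symplectic embedding;
\item[--] $J$ is a structure on $M\setminus\psi(0)$, tamed by both $\om$ and $\om'$, and equal to $\psi_*I$ on the image of $\psi$;
\item[--] $\psi^*\om=r\om_0$ near $0$, for some constant $r>0$.
\end{itemize}
Define $\pi:\Qq_s\to\Pp$ by $\pi(\om',\psi,J)=(\psi(\cdot/\sqrt r),J)$, and let $\Uu_s$ be its image.

\begin{prop}\label{prop:model}
The set $\Uu_s$ is open, and passing to germs gives a weak equivalence $\Pp_s\to\Uu_s$. Hence the restriction maps and the map $j$ are modeled by the inclusions $\Uu_s\subset\Uu_{s'}\subset\Pp$, for $s'<s$.
\end{prop}

\begin{proof}
We identify $\Pp_s$ with the subspace $\{\om'=\om\}$ of $\Qq_s$. Given a triple in $\Qq_s$, the forms $\om_u=(1-u)\om+u\om'$, $0\le u\le1$, are symplectic. Moser's argument, with the Hodge primitive of $\om'-\om$, gives an isotopy $f_u$ with $f_u^*\om_u=\om$. The triples $(f_u^*\om',f_u^{-1}\psi,f_u^*J)$ define a deformation retraction of $\Qq_s$ onto $\Pp_s$. It remains to study $\pi$.

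There is a {\em shrinking operation} in the fibers of $\pi$. Suppose that the conditions on $\psi$ hold on $X(s_2)$, and let $s<s_1<s_2$. For $0<\eps\le1$, choose functions $g_\eps$ with $g_\eps'>0$, equal to $e^t/\eps$ for $t\le\log(\eps s_1)$ and to $e^t$ near $\log s_2$. Choose them continuously in $\eps$, with $g_1=e^t$. Replace $\om'$ by $d(g_\eps\al)$ in the chart $\psi$, and replace $\psi$ by $\psi(\sqrt\eps\,\cdot)$. This multiplies $r$ by $\eps$ and preserves the image under $\pi$.

Consider now a disc of pairs $(\phi,J)$ in $\Uu_s$, lifted to $\Qq_s$ near its boundary. By shrinking, we may assume that the lift satisfies $\psi=\phi(\sqrt r\,\cdot)$ for one constant $r$, as small as we wish. For this $\psi$ the admissible forms $\om'$ form a convex set, which is nonempty if $r$ is small. A form that is admissible for one pair gives admissible forms for all nearby pairs: transport it by small Hamiltonian diffeomorphisms matching the charts, and use that taming is an open condition on the compact complement of the chart. This proves openness. By compactness one value of $r$ works on the whole disc, and a partition of unity extends the lift. So $\pi:\Qq_s\to\Uu_s$ is a weak equivalence.
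\end{proof}

We next describe $\Uu_s$ by duality. Fix $(\phi,J)\in\Pp$, and put $p=\phi(0)$ and $W=M\setminus p$. The {\em end} of $W$ is a region $\{t\le t_0\}$, with $t_0<0$, on which $J=I$ and $\om=d(e^t\al)$. Extend $t$ to a negative function on $W$ which exceeds $t_0$ off the end, and extend $\al$ as $-dt\circ J$. Fix a $J$-invariant metric equal to $dt^2+\al^2+d\al(\cdot,J\cdot)$ on the end. There we write $v=v_0+v_\xi$ according to the splitting $\langle\p_t,R\rangle\oplus\xi$, so that
$$dt\wedge\al(v,Jv)=|v_0|^2,\qquad d\al(v,Jv)=|v_\xi|^2 .$$

A {\em cycle} is a current on $W$ of the form $T(\beta)=\int\beta(v,Jv)\,d\nu$, where $\nu$ is a positive Radon measure on the unit tangent bundle, which vanishes on differentials of compactly supported $1$-forms. Pairing with closed forms that vanish near $p$ defines its class $[T]\in H_2(M;\R)$.

For $f$ compactly supported in $(-\infty,t_0)$ we have $T(f'dt\wedge\al)=-T(f\,d\al)$. Hence $t$ pushes $|v_0|^2\nu$ forward to $a(t)\,dt$, where $a\ge0$ is nondecreasing, and it pushes $|v_\xi|^2\nu$ forward to $da$. Define the {\em action} of $T$ by $\Aa(T)=\lim_{t\to-\infty}a(t)$. We obtain
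\begin{equation}\label{eq:mass}
\int_{t<t_0}|v_\xi|^2\,d\nu<\infty,\qquad \lim_{N\to\infty}\frac{\nu(t\ge-N)}{N}=\Aa(T).
\end{equation}
Cutting off $\al$ and $e^t\al$ far out on the end gives
\begin{equation}\label{eq:stokes}
T(d\al)=-\Aa(T),\qquad T(\om)=\om([T]).
\end{equation}
In particular $\om([T])>0$ if $T\ne0$. For a curve with one end, asymptotic to $\Ga$, the action is $\Aa(\Ga)$.

\begin{prop}\label{prop:duality}
The pair $(\phi,J)$ lies in $\Uu_s$ if and only if $\om([T])>s\Aa(T)$ for every nonzero cycle $T$.
\end{prop}

\begin{proof}
Suppose that $(\phi,J)\in\Uu_s$. Then $J$ is tamed by a cohomologous form $\om'$ equal to $d(e^t\al)/r$ on $\{t\le\log(rs_1)\}$, for some $s_1>s$ and some small $r$. So
$$\om([T])=T(\om')\ge r^{-1}\int_{-\infty}^{\log(rs_1)}e^ta(t)\,dt\ge s_1\Aa(T).$$
Together with $\om([T])>0$, this gives the strict inequality.

Conversely, put $\Omega=\om+s\,d\al$. On the end it equals $d((s+e^t)\al)$ and tames $J$. By \eqref{eq:stokes}, the hypothesis says that $T(\Omega)>0$ for every nonzero cycle. Let $W_n=\{t\ge-n\}$. We claim that for some large $n$ there is a $1$-form $\beta$ on $W_n$, zero at all points of $\p W_n$, such that $\Omega+d\beta$ tames $J$ on $W_n$.

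If not, the Hahn--Banach theorem gives nonzero positive measures $\nu_n$ over $W_n$ whose currents satisfy $T_n(\Omega)\le0$ and $T_n(d\beta)=0$ for all such $\beta$. Since $\Omega$ tames $J$ on the end, we can normalize $\nu_n$ to have mass $1$ over the compact set $\{t\ge t_0-2\}$. The corresponding functions $a_n$ are monotone on $(-n,t_0)$, so $a_n\le1$ on $(-n,t_0-1)$. Thus the masses are locally bounded, and a subsequence converges to a nonzero cycle $T$. If $0\le\chi\le1$ has compact support and equals $1$ off the end, then $T_n(\chi\Omega)\le T_n(\Omega)\le0$. Hence $T(\Omega)\le0$. This contradiction proves the claim.

Choose $g:[0,\infty)\to[0,1]$ equal to $0$ near $0$ and to $1$ on $[\eps,\infty)$, with $|xg'(x)|\le\eps$. Evaluating $g$ at $t+n$, we have
$$\Omega+d(g\beta)=(1-g)\Omega+g(\Omega+d\beta)+O(\eps).$$
For small $\eps$ this form tames $J$ on $W$, and it equals $d((s+e^t)\al)$ for $t\le-n$. Farther out, replace $s+e^t$ by a function with positive derivative that equals $e^t/r$ on a neighborhood of $\{t\le\log(rs)\}$, where $r$ is small. The resulting form $\om'$ is smooth on $M$ and cohomologous to $\om$, and $(\om',\phi(\sqrt r\,\cdot),J)\in\Qq_s$.
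\end{proof}

\section{The stability of $\Emb(X(s),\mu)$ between critical values}\label{se:stability}

In this section and the next, $X$ is nondegenerate and $\tau=\tau(X)<1$. We write $\slk$ for the self-linking number of a transverse link.

\begin{lemma}\label{le:dynamics}
Distinct simple orbits link positively. Each simple orbit $\ga$ has $\rot(\ga)>0$ and $\slk(\ga)\ge-1$, with equality exactly when $\ga$ is unknotted. Every disc orbit has action at most $\tau$, so there are finitely many of them.
\end{lemma}

\begin{proof}
Integrating $d\arg w$ along another simple orbit $\ga'$, and linearizing along $\ga$, we get
$$\lk(\ga,\ga')\ge\Aa(\ga')/\tau,\qquad \rot(\ga)\ge\Aa(\ga)/\tau .$$
If $d\arg w(R)>0$, then $\arg w$ is an open book supporting $\xi$. Hence $\slk(\ga)=2g-1$, where $g$ is the genus of the pages, which is the genus of $\ga$. If $g=0$, the return map preserves a finite area on an open disc. By Brouwer's translation theorem it has a fixed point. This gives an orbit $\ga'$ with $1=\lk(\ga',\ga)\ge\Aa(\ga)/\tau$. Finally, $m\rot(\ga)\le1$ implies $m\Aa(\ga)\le\tau$.
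\end{proof}

Fix $\tau_0\in(\tau,1)$. For each of the finitely many unknotted simple orbits, fix a defining function with $\inf d\arg w(R)>2\pi/\tau_0$. Choose $I$ so that $dw|_\xi$ is complex linear along that orbit.

Given $(\phi,J)\in\Pp$, a {\em curve} is a somewhere injective $J$-holomorphic sphere of finite energy in $W$, with finitely many punctures or none. A {\em plane} is a curve with one puncture. Put $A=B-kF$, so that $\om(A)=\la$. By Proposition~\ref{prop:model}, the following result implies Theorem~\ref{thm:walls}(1).

\begin{theorem}\label{thm:criterion}
For $s\le1$, the complement of $\Uu_s$ in $\Pp$ consists of the pairs that admit a plane in class $A$ asymptotic to a disc orbit $\Ga$ with $s\Aa(\Ga)\ge\la$.
\end{theorem}

We deduce it from two lemmas, proved at the end of the section.

\begin{lemma}\label{le:curves}
Every $(\phi,J)\in\Pp$ has a plane $C_F$ in class $F$, and exactly one curve $C_S$ whose class is of the form $B-iF$ with $i\ge1$ if it has any such curve; otherwise it has a curve $C_S$ in class $B$. In either case $[C_S]=B-iF$ with $0\le i\le k$. Each of $C_F,C_S$ is embedded, and is either closed or a plane asymptotic to a disc orbit.
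\end{lemma}

\begin{lemma}\label{le:intersection}
Let $C$ be $C_F$ or $C_S$. Every cycle is of the form $T'+nC$, where $n\ge0$ is real and $T'$ is a cycle with no mass over $C$. For any cycle $T'$ with no mass over $C$ one has $[T']\cdot[C]\ge0$, and if $C$ is a plane then
$$[T']\cdot[C]\ge\Aa(T')/\tau_0 .$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
A plane as in the statement violates the inequality of Proposition~\ref{prop:duality}. Suppose there is none. Write any cycle as
\begin{equation}\label{eq:decomposition}
T=T'+n_FC_F+n_SC_S,
\end{equation}
where $T'$ has no mass over either curve. It suffices to check the inequality for each nonzero summand. The class $[\om]$ is dual to $[C_S]+(\mu+i)F$. So $\om([T'])\ge\Aa(T')/\tau_0$, which settles $T'$ because $\tau_0<1$ and $\om([T'])>0$. The curve $C_F$, and the curve $C_S$ if $i<k$, have area at least $1$ and action at most $\tau<1$. If $i=k$, the inequality for $C_S$ is our assumption.
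\end{proof}

\begin{cor}\label{cor:rigid}
If $k\ge1$, any cycle in class $A$ is equal to $C_S$.
\end{cor}

\begin{proof}
In \eqref{eq:decomposition} we have $0\le[T']\cdot F=1-n_S$ and $0\le[T']\cdot[C_S]=2in_S-i-k-n_F$. These force $i=k$, $n_S=1$ and $n_F=0$. Then $[T']=0$, so $T'=0$.
\end{proof}

\subsection{Existence of curves in the fiber and section classes}

We use the asymptotic estimates of \cite{HWZ,Si}, in the form given in \cite[\S5]{Hu}. Let $N$ be large. A negative end of a curve at $\ga^m$ meets $\{t=-N\}$ in a transverse braid around $\ga$. In the Seifert framing, its writhe is at least $(m-1)\lceil m\rot(\ga)\rceil$. Two distinct ends at $\ga^m$ and $\ga^{m'}$ have linking number at least $\min(m\lceil m'\rot(\ga)\rceil,m'\lceil m\rot(\ga)\rceil)$.

\begin{proof}[Proof of Lemma~\ref{le:curves}]
By these estimates and Lemma~\ref{le:dynamics}, any two distinct ends link positively. The knot $K$ of an end at $\ga^m$ satisfies
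$$\slk(K)\ge m\slk(\ga)+(m-1)\lceil m\rot(\ga)\rceil\ge-1,$$
and $\slk(K)=-1$ forces $\ga^m$ to be a disc orbit. For a curve $C$ in class $aB+bF$ with ends $K_1,\dots,K_q$, the relative adjunction formula reads
$$2(a-1)(b-1)=2\delta(C)+\sum_l(\slk(K_l)+1)+2\sum_{l<l'}\lk(K_l,K_{l'}),$$
where $\delta(C)\ge0$ vanishes only if $C$ is embedded. Thus $(a-1)(b-1)\ge0$. In the case of equality, $C$ is embedded and has at most one end, at a disc orbit. Since $a\mu+b>0$, it also follows that either $a\ge1$ or $[C]=F$.

Replace $I$ near $p$ by smaller and smaller dilates of a fixed smooth tame structure on $\R^4$ that equals $I$ outside $X$. This stretches the neck along $Y$. For each of these structures there are stable spheres through $p$ in classes $F$ and $B$ \cite{Gr}. By the compactness theorem \cite{BEHWZ,CiM} they converge to buildings. The top levels consist of covers of curves in $W$, have total classes $F$ and $B$, and have at least one end. By the preceding paragraph, the first top level is a single plane. The second consists of curves in class $F$ and one curve in a class $B-iF$ with $i\ge0$. Positivity of area gives $i\le k$.

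Finally, the intersection number of two distinct curves is the sum of their intersections in $W$ and the linking numbers of their ends. It is therefore nonnegative, which gives the uniqueness for $i\ge1$.
\end{proof}

\subsection{Intersections of cycles with a punctured curve}

\begin{proof}[Proof of Lemma~\ref{le:intersection}]
Let $\kappa=2\pi/\tau_0$ if $C$ is a plane, and $\kappa=0$ if $C$ is closed.

\smallskip
{\em Step 1.} We construct a function $\rho\le0$ and a $1$-form $\theta$ on $W\setminus C$ such that
\begin{enumerate}
\item[(a)] $\rho\to-\infty$ along $C$, and $d\theta=-2\pi c$, where $c$ is a closed form on $M$, dual to $[C]$ and zero near $p$;
\item[(b)] the form $e=\theta\circ J-d\rho$ is bounded, and $e(\p_t)\ge\kappa$ for $t\ll0$.
\end{enumerate}
They are defined by $\nabla S/S=d\rho+\sqrt{-1}\,\theta$. Here $S$ is a section over $W$ of a Hermitian line bundle on $M$ dual to $[C]$, and $\nabla$ is a unitary connection, trivial near $p$. We take $S$ to vanish transversally exactly on $C$, with complex linear derivative there. Then $\bar\p S/S$, and hence $e$, is locally bounded on $W$. Such a section, once given far out on the end, extends to $W$ by the usual Thom construction in a tubular neighborhood of $C$. The sections below are bounded, so multiplying by a constant ensures $\rho\le0$.

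If $C$ is closed, take $S$ constant on the far end. Otherwise $C$ is asymptotic to some $\ga^m$, with chosen defining function $w$. Use coordinates $(t,\vartheta,w)$ near $\R\times\ga$, with $\vartheta$ running along $\ga$. For $t\ll0$, the curve is locally a union of $m$ disjoint graphs $w=f_l(t,\vartheta)$, and $f_l\to0$ with all derivatives as $t\to-\infty$. Since $dw$ is complex linear along $\R\times\ga$, there are unique small functions $b_l(t,\vartheta)$, which also tend to $0$ with all derivatives, such that
$$w_l=(w-f_l)+b_l\,\overline{(w-f_l)}$$
has complex linear differential along the $l$-th graph. Multiply $f_l$ and $b_l$ by a fixed cutoff in $|w|$, so that $w_l=w$ away from $\ga$. The product $S=\prod_lw_l$ is then well defined on the far end.

The form $\bar\p w_l$ has bounded derivatives and vanishes where $w_l$ does. So $\bar\p w_l/w_l$ is uniformly bounded, and so is $e$. Moreover
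$$e(\p_t)=\sum_l\operatorname{Im}\frac{Rw_l-\sqrt{-1}\,\p_tw_l}{w_l}.$$
In the coordinates $(t,\vartheta,w_l)$, the $l$-th numerator vanishes when $w_l=0$. As $t\to-\infty$, it converges in $C^1$ to the function that expresses $Rw$ in the coordinates $(\vartheta,w)$. Hence each term is at least $\inf d\arg w(R)-o(1)$, uniformly. This proves (b).

\smallskip
{\em Step 2.} Let $T$ be a cycle, with measure $\nu$. Fix $\eta>0$ and put $\sigma=\rho+\eta t$. This function is negative and proper on $W\setminus C$. For large $N$, choose a smooth function $\chi$ on $(-\infty,0]$, zero on $(-\infty,-N-1]$, with $\chi(0)=1$ and $0\le\chi'\le1/N$. Then $g=\chi(\sigma)$ has compact support in $W\setminus C$ and tends to $1$ there as $N\to\infty$. Since $T$ is closed,
\begin{equation}\label{eq:parts}
T(dg\wedge\theta)=2\pi T(gc),\qquad T(dg\wedge\al)=-T(g\,d\al).
\end{equation}
The measure $\nu_N=\chi'(\sigma)\nu$ is at most $\nu/N$ and is supported in $\{t\ge-(N+1)/\eta\}$. So its mass over any fixed compact set tends to $0$. By \eqref{eq:mass} and the Cauchy--Schwarz inequality,
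\begin{equation}\label{eq:weights}
\limsup_{N\to\infty}\int d\nu_N\le\frac{\Aa(T)}\eta,\qquad \lim_{N\to\infty}\int_{t<t_0}|v_\xi|\,d\nu_N=0.
\end{equation}

For a unit vector $v$, let $x,u,y\in\R^2$ be the pairs of values of $d\rho$, $dt$, $e$, respectively, on $v$ and $Jv$. The vectors $u$ and $y$ are bounded independently of $\eta$. Put $z=x+\eta u$. Then
$$d\sigma\wedge\theta(v,Jv)=\langle z,x+y\rangle,\qquad d\sigma\wedge\al(v,Jv)=\langle z,u\rangle .$$
As $\langle z,x+y\rangle\ge\frac12|z|^2-\frac12|y-\eta u|^2$, the first identity in \eqref{eq:parts} shows that $\int|z|^2d\nu_N$ stays bounded. For a compactly supported $1$-form $\beta$, it follows that
$$T(g\,d\beta)=-T(dg\wedge\beta)=O(N^{-1/2}).$$
Thus the restriction $T'$ of $T$ to $W\setminus C$, extended by zero, is a cycle. The remainder is a closed positive current carried by the connected, properly embedded surface $C$. By the constancy theorem it equals $nC$ with $n\ge0$.

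\smallskip
{\em Step 3.} Suppose now that $T$ has no mass over $C$. Expanding gives the identity
\begin{multline*}
\langle z,x+y\rangle=(\kappa+\eta)\langle z,u\rangle-\eta^2|u|^2\\
+\big(|x|^2+\langle x,y-\kappa u\rangle\big)+\eta\big(\langle u,y\rangle-\kappa|u|^2\big).
\end{multline*}
The first bracket on the second line is at least $-\frac14|y-\kappa u|^2\ge-D$, where $D$ does not depend on $\eta$. On the end we have $|u|=|v_0|\le1$ and $\langle u,y\rangle=e(\p_t)|u|^2+O(|v_\xi|)$. So by (b) the second bracket is at least $-O(|v_\xi|)$ for $t\ll0$.

Integrate against $\nu_N$ and let $N\to\infty$. By \eqref{eq:stokes}, \eqref{eq:parts} and \eqref{eq:weights},
$$2\pi\,[T]\cdot[C]\ \ge\ (\kappa+\eta)\Aa(T)-(\eta^2+D)\frac{\Aa(T)}\eta\ =\ \Big(\kappa-\frac D\eta\Big)\Aa(T).$$
Letting $\eta\to\infty$ completes the proof.
\end{proof}

\section{The change of homology at a critical value}\label{se:walls}

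We prove Theorem~\ref{thm:walls}(2). Since disc orbits have action less than $1$, the hypothesis implies $\la<1$, and so $k\ge1$. For a disc orbit $\Ga$, let $\Zz_\Ga\subset\Pp$ be the set of pairs with a plane in class $A$ asymptotic to $\Ga$. By Theorem~\ref{thm:criterion} and Lemma~\ref{le:curves},
$$\Uu_{s'}\setminus\Uu_s=\bigsqcup_{\Ga\in\mathcal D}\Zz_\Ga .$$

\begin{lemma}\label{le:stratum}
For $\Ga\in\mathcal D$, the set $\Zz_\Ga$ is closed in $\Uu_{s'}$. Its preimage in each $\Pp_r$ is a submanifold of codimension $d(\Ga)\ge4$, and the restriction maps $\Pp_r\to\Pp_{r'}$ are transverse to these submanifolds.
\end{lemma}

\begin{proof}
Locally we may keep $\phi$ fixed, by using Hamiltonian diffeomorphisms. Let structures in $\Zz_\Ga$ converge to $J$ in $\Uu_{s'}$. A subsequence of their planes converges to a building. Its top level is the curve $C_S$ of $J$, by Corollary~\ref{cor:rigid}. By Stokes' theorem this is a plane of action at least $\Aa(\Ga)$, and equality holds because $(\phi,J)\in\Uu_{s'}$. So the lower levels have zero $d\al$-energy. They have genus zero and one end on each side, and are therefore trivial. Thus $(\phi,J)\in\Zz_\Ga$, and the planes converge without breaking.

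Write $\Ga=\ga^m$. Since $\slk(\ga)=-1$, the rotation number of $\ga$ in a global trivialization is $1+\rot(\ga)$. So $\CZ(\Ga)\ge3$. In this trivialization the normal bundle of the plane has relative Chern number $c_1(A)-1=1-2k$. The normal Cauchy--Riemann operator has index
$$1+2(1-2k)-\CZ(\Ga)=-d(\Ga).$$
A nonzero element of its kernel would have only positive zeros, and their number would be at most $1-2k-\lceil\CZ(\Ga)/2\rceil<0$ (see \cite[\S2]{We}). So the kernel vanishes and the cokernel has dimension $d(\Ga)$.

The plane is not contained in $\phi(X(r))$. By unique continuation, variations of $J$ supported outside $\phi(X(r))$ surject onto the cokernel. By the implicit function theorem and the convergence just proved, the stratum is locally the zero set of a submersion to $\R^{d(\Ga)}$. The same variations give the transversality assertion.
\end{proof}

\begin{lemma}\label{le:stratumtype}
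The space $\Zz_\Ga$ is nonempty. If $\Ga$ is simple, it is weakly equivalent to $\Symp(M_\mu)$.
\end{lemma}

\begin{proof}
The tame structures that make a given symplectic surface holomorphic and equal $I$ near $p$ form a contractible space. So $\Zz_\Ga$ is weakly equivalent to the space of pairs $(\phi,C)$, where $C$ is an embedded symplectic plane in class $A$ whose end is $I$-holomorphic and asymptotic to $\Ga$. For a positively transverse knot $K\subset Y$, let $\Ss(K)$ be the analogous space in which the end is part of $\R\times K$.

Let $K_u$ be a transverse isotopy. On the surface $(t,K_{g(t)}(\vartheta))$, the form $\om_0$ is
\begin{equation}\label{eq:trace}
e^t\big(\al(\p_\vartheta K)+g'(t)\,d\al(\p_uK,\p_\vartheta K)\big)\,dt\wedge d\vartheta ,
\end{equation}
which is positive if $g'$ is small. Inserting such a surface far out on the end defines a map $\Ss(K_0)\to\Ss(K_1)$ on compact families. The reversed isotopy gives a homotopy inverse, because a path followed by its reverse contracts through equally slow paths. By Eliashberg's theorem \cite{El}, every transverse unknot with $\slk=-1$ is transversely isotopic to $K_*=Y\cap(\C\times0)$.

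An element of $\Ss(K_*)$ is a smooth symplectic sphere in class $A$, together with a Darboux germ adapted to it. Up to homotopy, the germ amounts to a point of the sphere, a unit tangent vector and a unit normal vector. By \cite{Ab,AM}, the orbit map identifies the space of symplectic spheres in class $A$, up to weak equivalence, with $\Symp(M_\mu)/(S^1\times SO(3))$. Here $S^1\times SO(3)$ is the K\"ahler isometry group of the Hirzebruch surface with negative section $A$. It acts simply transitively on the adapted unitary frames along that section. The five lemma gives $\Ss(K_*)\simeq\Symp(M_\mu)$.

Let $\Ga=\ga$ be simple. An end is then the graph of a function $f(t,\vartheta)$ that tends smoothly to $0$. Take a cutoff $\chi(t)$ supported far out and equal to $1$ near $-\infty$. The graphs of
$$(1-\chi(t))f(t,\vartheta)+\chi(t)f(t-u,\vartheta),\qquad 0\le u\le\infty,$$
are symplectic and have holomorphic ends. They deform compact families into $\Ss(\ga)$, and they preserve $\Ss(\ga)$. Hence $\Zz_\ga\simeq\Ss(\ga)\simeq\Symp(M_\mu)$.

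Let $\Ga=\ga^m$ with $m\ge2$. Since $\lceil m\rot(\ga)\rceil=1$, the linearized equation on the negative half-cylinder has a solution $e^{\delta t}f(\vartheta)$, where $\delta>0$ and $f$ has winding number $1$ in the Seifert framing \cite{HWZ}. It solves the nonlinear equation up to $O(e^{2\delta t})$. On a half-cylinder without boundary conditions, the linearized operator is onto in a weighted space with exponent slightly above $\delta$. The implicit function theorem therefore gives an $I$-holomorphic end with this leading term. Its slices $K_t$ are $(m,1)$-cables of $\ga$, hence unknots with $\slk=-1$. Since $d\al\ge0$ on this end, \eqref{eq:trace} is positive for these slices whenever $0\le g'\le1$. So the end can be joined to a cylinder $\R\times K_{t_1}$, and then, after translation, to a plane in $\Ss(K_{t_1})\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walls}(2)]
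Apply excision and the Thom isomorphism modulo $2$ to the closed submanifolds of Lemma~\ref{le:stratum}, as in \cite{Ab}, and let $r\to0$. This gives
$$H_*(\Uu_{s'},\Uu_s;\Z/2)\cong\bigoplus_{\Ga\in\mathcal D}H_{*-d(\Ga)}(\Zz_\Ga;\Z/2).$$
Proposition~\ref{prop:model} and Lemma~\ref{le:stratumtype} finish the proof.
\end{proof}

\section{Return times near toric domains}\label{se:return}

Let $\ga$ be a simple orbit and $\nu$ an invariant probability measure on $Y\setminus\ga$. Put $\lk(\ga,\nu)=\frac1{2\pi}\int d\arg w(R)\,d\nu$. This is the mean winding rate of trajectories around $\ga$. It does not depend on the defining function, since the arguments of two of them differ by a bounded function. The next lemma is a quantitative form of the Schwartzman--Fried criterion for cross sections \cite{Fr}.

\begin{lemma}\label{le:average}
Let $\ga$ be a simple orbit of a nondegenerate domain, and let $\kappa>0$. If $\rot(\ga)\ge\kappa\Aa(\ga)$ and $\lk(\ga,\nu)\ge\kappa$ for all $\nu$, then $\tau(\ga)\le1/\kappa$.
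\end{lemma}

\begin{proof}
Let $\kappa''<\kappa'<\kappa$. We first find a frame along $\ga$, in the Seifert class, in which the linearized flow turns every ray at more than $\kappa'$ turns per unit time. If $\ga$ is elliptic, make the flow a uniform rotation. If $\ga$ is hyperbolic, write the flow at time $x$ as $\exp(xH)$ followed by the rotation through $2\pi x\rot(\ga)/\Aa(\ga)$, where $H$ has real eigenvalues $\pm b$. A change of frame conjugates $H$ to $\left(\begin{smallmatrix}0&b^2/N\\N&0\end{smallmatrix}\right)$. This matrix turns rays with angular velocity at least $-b^2/N$, so a large $N$ works.

Choose $w$ inducing this frame. The bounded function $f=d\arg w(R)/2\pi$ exceeds $\kappa'$ near $\ga$. Extend it by $\kappa'$ on $\ga$. It is then lower semicontinuous, and its mean for every invariant probability measure on $Y$ is at least $\kappa'$. These measures form a compact set, so there is a smooth $f_1\le f$ all of whose means exceed $\kappa''$. A sufficiently long time average of $f_1$ exceeds $\kappa''$ everywhere, and it has the form $f_1+Rg$ with $g$ smooth. The defining function $e^{2\pi\sqrt{-1}g}w$ shows that $\tau(\ga)\le1/\kappa''$.
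\end{proof}

For a right-handed flow, Ghys' linking form \cite{Gh} is continuous and positive on pairs of invariant probability measures. So it is bounded below by some $c>0$. If the flow is nondegenerate, the lemma gives $\tau(\ga)\le1/(c\Aa(\ga))$. Hence $\tau(X)<\infty$, as stated in the introduction.

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
On the toric boundary in (2), the arguments of $z_1$ and $z_2$ advance at $h_1$ and $h_2$ turns per unit time. Put $q=h_2/h_1$ and $\ga_l=Y\cap\{z_l=0\}$. We prove the following statement.

\smallskip
\noindent$(*)$ {\em Let nondegenerate domains $X'$ converge smoothly to $X$. Suppose that they have closed orbits converging to $\ga_1$, and that either the same holds for $\ga_2$ or $q\ge1$. Then $\limsup\tau(X')\le T$.}
\smallskip

After diffeomorphisms close to the identity, the perturbed flows live on $Y$ and the orbits in question are exactly the $\ga_l$. The real blow-up of $Y$ along $\ga_1$ is a solid torus $S^1\times\bar D$, with coordinates $x=\arg z_1/2\pi$ and $\zeta$, where $\arg\zeta=\arg z_2$. The flows lift to smoothly close flows on it. The function $z_1$ then shows that $\limsup\tau(\ga_1)\le T$.

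Use $x$ as time. The unperturbed flow rotates the circle through $\zeta$ at the rate $q(\zeta)$. If $|\zeta|\ge|\zeta'|$ and $\zeta\ne\zeta'$, the chord $\zeta-\zeta'$ makes an acute angle with $\zeta$. So in time $N$ it makes $Nq(\zeta)$ turns, up to an error of $1/2$. Given $\eps>0$, fix an integer $N$ with $\eps N\min q\ge1$. If $X'$ is close enough to $X$, then $C^1$-closeness of the flows gives two estimates on every interval of length $N$, in terms of initial positions:
\begin{itemize}
\item[--] each such chord, and each tangent vector at $\zeta$, makes between $(1-\eps)Nq(\zeta)$ and $(1+\eps)Nq(\zeta)$ turns;
\item[--] the trajectory of $\zeta$ takes Reeb time at most $(1+\eps)N/h_1(\zeta)$.
\end{itemize}

A simple orbit $\ga\ne\ga_1$ is a braid, with strands $\zeta_l(x)$. The argument of $\prod_l(\zeta-\zeta_l(x))$ has degree one on a meridian of $\ga$ and degree zero on a meridian of $\ga_1$. It therefore computes winding around $\ga$. Consider a trajectory starting at $\zeta$, on an interval of length $N$. Every strand contributes positively to its winding. If some strand starts with $|\zeta_l|\le|\zeta|$, the winding is at least $(1-\eps)Nq(\zeta)$.

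Otherwise the winding is at least $(1-\eps)N\sum_lq(\zeta_l)$, and we claim that $\sum_lq(\zeta_l)\ge1/(1+\eps)$. This is clear if $q\ge1$. In the other case $\ga_2=\{\zeta=0\}$ is an orbit distinct from $\ga$. The first estimate shows that the integer $\lk(\ga,\ga_2)$ is positive and at most $(1+\eps)\sum_lq(\zeta_l)$, which proves the claim.

In all cases the winding per unit of Reeb time is at least
$$\frac{1-\eps}{(1+\eps)^2}\min(h_1,h_2)\ge\frac{1-\eps}{(1+\eps)^2\,T}.$$
The same bound holds for $\rot(\ga)/\Aa(\ga)$: take $\zeta$ on $\ga$, and replace the chord to its own strand by a tangent vector. Lemma~\ref{le:average} now gives $(*)$.

For (2), perturb $h$ so that $\ga_1$ and $\ga_2$ are nondegenerate. They then persist under further perturbation, and $(*)$ applies. For (1) we have $q=b/a\ge1$ and $T=b$. If $a<b$, the short orbit $\ga_1$ is nondegenerate and persists. If $a=b$, every nearby domain has a closed orbit close to a Hopf fiber \cite{Wei}, and a unitary map moves that fiber to $\ga_1$. This proves the bound on $\tau$. The bound on $\ell$ holds because $\ell$ is lower semicontinuous, by the Arzel\`a--Ascoli theorem.
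\end{proof}

\section{The homotopy type of $\Emb(X,\mu)$}\label{se:type}

One more comparison is needed for the main theorem. It says that above all the critical values, the shape of the domain no longer matters.

\begin{lemma}\label{le:compare}
Let $X,X'$ be nondegenerate domains, both with $\tau<1$ and $\ell\ge\la$. Then $\Emb(X,\mu)$ and $\Emb(X',\mu)$ are weakly equivalent. If $X'\subset\Int X$, the restriction map is a weak equivalence.
\end{lemma}

\begin{proof}
Disc orbits exist by Lemma~\ref{le:curves}, so $\la<1$ and $k\ge1$. We use primes for the objects attached to $X'$. By Theorem~\ref{thm:criterion}, $\Uu_1$ is the set $\Vv$ of pairs with no plane in class $A$. Likewise $\Uu_1'=\Vv'$.

Let $(\phi,J)\in\Pp_r$ represent a point of $\Vv$. We claim that it has a neighborhood, and an $\eps>0$, with the following property: no tame modification of a pair in this neighborhood, made inside the image of $X(\eps)$ and equal to $I$ or $I'$ near the center, has a plane in class $A$.

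Otherwise we obtain such planes for structures converging to $J$ on compact subsets of $W$. They have area $\la$, so a subsequence converges to a cycle in class $A$. Each plane is connected, approaches the center and leaves the chart. By the monotonicity lemma, the support of the limit meets every level of $t$ on the end. By Corollary~\ref{cor:rigid} the limit is a plane, which is a contradiction.

Modifying $J$ in this way to a structure equal to $I'$ near the center involves only contractible choices. It defines, up to homotopy, a map to $\Vv'$ from the preimage of $\Vv$ in each $\Pp_r$, compatibly with restriction. There is a similar construction in the other direction. On a compact family, the composite is a modification inside a small $X(\eps)$ that equals $I$ near the center. It contracts to the trivial modification through modifications of the same kind, and by the claim this homotopy stays in $\Vv$. The same holds for the other composite. Hence the resulting map $\Pp_1\to\Vv'$ is a weak equivalence, and Proposition~\ref{prop:model} gives the first assertion.

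If $X'\subset\Int X$, take a tame structure $I_1$ equal to $I'$ on $X'$ and to $I$ near and outside $\p X$. Modify each element of $\Pp_1$ by the dilate of $I_1$ supported in $X(\eps)$, for $0<\eps\le1$. The forms produced by the shrinking operation equal $\om_0/\eps$ on $X(\eps)$. They show that all these modifications lie in $\Uu'_1$. For $\eps=1$ we get the restriction map, and for small $\eps$ the equivalence constructed above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $X$ is nondegenerate. If $\tau(X)<\la$, every disc orbit has action less than $\la$, by Lemma~\ref{le:dynamics}. Theorem~\ref{thm:criterion} gives $\Uu_1=\Pp$, which proves (1). In general, $\Uu_1$ is obtained from the connected space $\Pp$ by removing, in finitely many steps, closed submanifolds of codimension at least $4$ (Lemma~\ref{le:stratum}). So it is nonempty and connected.

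For a general $X$, choose nondegenerate domains $X_n\to X$ with $\tau(X_n)\to\tau(X)$. Dilate them by factors tending to $1$ and pass to a subsequence. We may then assume that $X\subset\Int X_{n+1}$, that $X_{n+1}\subset\Int X_n$, that $\ell(X_n)\ge\ell(X)$, and that the $X_n$ satisfy the same strict upper bounds on $\tau$ as $X$. The homotopy groups of $\Emb(X,\mu)$ are the direct limits of those of $\Emb(X_n,\mu)$. This proves nonemptiness, connectedness and (1).

In case (2), all the maps of this direct system are weak equivalences, by Lemma~\ref{le:compare}. So $\Emb(X,\mu)$ has the common weak homotopy type described in that lemma. By Proposition~\ref{prop:examples}, the same applies to $B^4(c)$ for $\la\le c<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $m$ be a large power of $2$, and put $\delta=1/(7m^2)$. The moment image of $Q$ is a quarter of the unit disc. Choose $\varphi$ with $\sin\varphi$ very close to $1/(1.9m)$ and $\tan\varphi$ irrational. Replace the two boundary arcs of angle $\varphi$ adjacent to the axes by the tangent segments at their inner endpoints. Smooth the two junctions, keeping convexity and symmetry, and dilate very slightly. Since $1/\cos\varphi<1+\delta$, we obtain a toric domain $X$ with
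$$Q\subset\Int X,\qquad X\subset\Int Q(1+\delta),\qquad h_1,h_2\ge1/(1.91m).$$
The two axis orbits have rotation number $\tan\varphi<1/m$. So their $m$-th iterates are disc orbits, with a common action $L\in(m,m(1+\delta))$.

The action of any other closed orbit is the value of the support function of the moment image at a pair $(a,b)$ of nonnegative integers other than $(m,0)$ and $(0,m)$. It lies between $\sqrt{a^2+b^2}$ and $(1+\delta)\sqrt{a^2+b^2}$. A power of $4$ is not a sum of two positive squares, so $|a^2+b^2-m^2|\ge1$. Hence $L$ is the only action in the interval $[m(1-2\delta),m(1+3\delta)]$.

Perturb $X$ to a nondegenerate domain, without changing its jet along the axes. The inclusions and the statements about $L$ persist, and $(*)$ gives $\tau(X)<1.92m$. Put
$$s_1=\frac{\la}{m(1+\delta)^2},\qquad s_2=\frac{\la}{m(1+\delta)},\qquad s_3=\frac\la m,\qquad s_4=\frac{\la(1+\delta)}m .$$
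As $\la\le1/2$, we have $\tau(X(s_4))<1$, so Theorem~\ref{thm:walls} applies. The only critical scale in $[s_1,s_4]$ is $\la/L\in(s_2,s_3)$.

Write $H_X(s',s)$ for the relative homology modulo $2$ of the restriction from $X(s)$ to $X(s')$. Theorem~\ref{thm:walls} shows that $H_X(s_2,s_4)\to H_X(s_1,s_3)$ is an isomorphism of nonzero groups. It factors through $H_Q(s_2,s_4)$, because
$$X(s_1)\subset Q(s_2)\subset X(s_2),\qquad X(s_3)\subset Q(s_4)\subset X(s_4).$$
Therefore $H_Q(s_2,s_4)\ne0$. Since $s_4\to0$ as $m\to\infty$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} Abreu, M., Topology of symplectomorphism groups of $S^2\times S^2$, Invent. Math. 131 (1998), 1--23.

\bibitem{AM} Abreu, M., McDuff, D., Topology of symplectomorphism groups of rational ruled surfaces, J. Amer. Math. Soc. 13 (2000), 971--1009.

\bibitem{AKP} Anjos, S., K\c{e}dra, J., Pinsonnault, M., Embeddings of symplectic balls into the complex projective plane, arXiv:2307.00556.

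\bibitem{AKP2} Anjos, S., K\c{e}dra, J., Pinsonnault, M., Embedding more than 8 symplectic balls in ${\bf CP}^2$, arXiv:2605.24161.

\bibitem{ALP} Anjos, S., Lalonde, F., Pinsonnault, M., The homotopy type of the space of symplectic balls in rational ruled 4-manifolds, Geom. Topol. 13 (2009), 1177--1227.

\bibitem{ALLP} Anjos, S., Li, J., Li, T.-J., Pinsonnault, M., Stability of the symplectomorphism groups of rational surfaces, arXiv:1911.00961.

\bibitem{BEHWZ} Bourgeois, F., Eliashberg, Y., Hofer, H., Wysocki, K., Zehnder, E., Compactness results in symplectic field theory, Geom. Topol. 7 (2003), 799--888.

\bibitem{CM} Chaidez, J., Munteanu, M., Essential tori in spaces of symplectic embeddings, arXiv:1903.08340.

\bibitem{CiM} Cieliebak, K., Mohnke, K., Compactness for punctured holomorphic curves, J. Symplectic Geom. 3 (2005), 589--654.

\bibitem{Co} Coyne, T., Obstructions in symplectic embedding problems for four-dimensional convex toric domains, arXiv:2610.07530.

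\bibitem{CG} Cristofaro-Gardiner, D., Symplectic embeddings from concave toric domains into convex ones, J. Differential Geom. 112 (2019), 199--232.

\bibitem{Ed} Edtmair, O., Disk-like surfaces of section and symplectic capacities, arXiv:2206.07847.

\bibitem{El} Eliashberg, Y., Legendrian and transversal knots in tight contact 3-manifolds, in: Topological methods in modern mathematics, Publish or Perish, 1993, 171--193.

\bibitem{FH} Florio, A., Hryniewicz, U., Quantitative conditions for right-handedness of flows, arXiv:2106.12512.

\bibitem{Fr} Fried, D., The geometry of cross sections to flows, Topology 21 (1982), 353--371.

\bibitem{Gh} Ghys, \'E., Right-handed vector fields \& the R\"ossler attractor, Japan. J. Math. 4 (2009), 47--61.

\bibitem{Gr} Gromov, M., Pseudo holomorphic curves in symplectic manifolds, Invent. Math. 82 (1985), 307--347.

\bibitem{GU} Gutt, J., Usher, M., Symplectically knotted codimension-zero embeddings of domains in $\R^4$, Duke Math. J. 168 (2019), 2299--2363.

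\bibitem{HWZ} Hofer, H., Wysocki, K., Zehnder, E., Properties of pseudo-holomorphic curves in symplectisations II, Geom. Funct. Anal. 5 (1995), 270--328.

\bibitem{Hu} Hutchings, M., Lecture notes on embedded contact homology, in: Contact and symplectic topology, Bolyai Soc. Math. Stud. 26, 2014, 389--484.

\bibitem{LP} Lalonde, F., Pinsonnault, M., The topology of the space of symplectic balls in rational 4-manifolds, Duke Math. J. 122 (2004), 347--397.

\bibitem{McA} McDuff, D., Symplectomorphism groups and almost complex structures, in: Essays on geometry and related topics, Monogr. Enseign. Math. 38, 2001, 527--556.

\bibitem{McE} McDuff, D., Symplectic embeddings of 4-dimensional ellipsoids, J. Topol. 2 (2009), 1--22.

\bibitem{P} Pinsonnault, M., Symplectomorphism groups and embeddings of balls into rational ruled 4-manifolds, Compos. Math. 144 (2008), 787--810.

\bibitem{Si} Siefring, R., Relative asymptotic behavior of pseudoholomorphic half-cylinders, Comm. Pure Appl. Math. 61 (2008), 1631--1684.

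\bibitem{Su} Sullivan, D., Cycles for the dynamical study of foliated manifolds and complex manifolds, Invent. Math. 36 (1976), 225--255.

\bibitem{Wei} Weinstein, A., Bifurcations and Hamilton's principle, Math. Z. 159 (1978), 235--248.

\bibitem{We} Wendl, C., Automatic transversality and orbifolds of punctured holomorphic curves in dimension four, Comment. Math. Helv. 85 (2010), 347--407.

\end{thebibliography}

\end{document}
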